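\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FS}{\mathrm{FS}}

\begin{document}

\title[Log canonical models and entropy]{Log canonical models, local volumes\\ and Perelman's entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a normal polarized variety with a tame K\"ahler metric of finite Perelman entropy has a log canonical model which is small and klt. The entropy gives a sharp lower bound for the local volumes of this model, and of every variety produced by the minimal model program with scaling. In particular, Perelman's no local collapsing theorem holds, in algebraic form, through all flips and divisorial contractions. We also characterize klt singularities by scalar curvature.
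\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are over $\C$ and have dimension $n\ge 2$. A klt surface singularity is a quotient $\C^2/G$, and its flat metric detects the order of $G$: balls around the origin have $1/|G|$ times the Euclidean volume. For a klt point $y\in Y$ of any dimension, the number $1/|G|$ is replaced by $\hvol(y,Y)/n^n$, where
$$\hvol(y,Y)=\inf_E\ A_Y(E)^n\cdot\vol(E)$$
is the \emph{local volume} \cite{Li,LX20}. Here $E$ runs over the prime divisors over $Y$ with center $y$, and $A_Y(E)$ is the log discrepancy.

The singularities of an arbitrary normal variety $X$ are measured by its \emph{log canonical model} $X^{lc}\to X$. This is the projective birational morphism, with reduced exceptional divisor $E^{lc}$, such that $(X^{lc},E^{lc})$ is log canonical and $K_{X^{lc}}+E^{lc}$ is ample over $X$. Odaka and Xu \cite{OX} constructed it when $K_X$ is $\Q$-Cartier, and the general case follows from the recent work on abundance \cite{OAI}. Their construction completed Odaka's theorem \cite{Oda} that K-semistable varieties are semi-log-canonical.

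K-stability is the algebraic counterpart of constant scalar curvature, so Odaka's theorem suggests that scalar curvature alone should control singularities. The analytic results in this direction \cite{BG,DoS,LX18} concern K\"ahler--Einstein metrics and use the Ricci curvature. We show that Perelman's entropy $\mu(\omega,t)$ \cite{Per}, which involves only the scalar curvature, is enough. The control is quantitative, and it persists along the minimal model program (MMP).

We consider \emph{tame} metrics (Definition \ref{d-tame}): the potential is bounded, and the volume form decays at most polynomially near the singular set. This includes K\"ahler metrics on manifolds and orbifolds, as well as K\"ahler currents with bounded potential which are smooth on the regular locus. A \emph{model at time $t$} (Definition \ref{d-model}) is a birational model on which $L+tK_X$ has become semiample, such as a step of the MMP with scaling of $L$.

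\begin{theorem}\label{t-main}
Let $X$ be a normal projective variety, $L$ an ample $\Q$-divisor and $\omega\in 2\pi c_1(L)$ a tame K\"ahler metric. Assume that $\mu(\omega,t_0)>-\infty$ for some $t_0>0$.
\begin{enumerate}
\item The log canonical model $X^{lc}\to X$ is small and $X^{lc}$ is klt. It is a model at every small rational time. If $K_X$ is $\Q$-Cartier, then $X$ itself is klt.
\item Every model $X'$ of $(X,L)$ at a time $t$ is klt, and for all $y\in X'$,
$$\hvol(y,X')\ \ge\ n^n\,e^{\mu(\omega,t)}.$$
\end{enumerate}
\end{theorem}

No equation is imposed on $\omega$, and $K_X$ need not be $\Q$-Cartier. The inequality is sharp (Example \ref{e-orb}). When $X$ is smooth the hypotheses hold automatically, and we obtain the following.

\begin{corollary}[No local collapsing for the MMP]\label{c-mmp}
Let $X$ be a projective manifold, $L$ an ample $\Q$-divisor and $\omega\in 2\pi c_1(L)$ any K\"ahler metric. Let $X=X_0\dashrightarrow X_1\dashrightarrow\cdots$ be a $K_X$-MMP with scaling of $L$, with scaling numbers $\infty=s_0>s_1\ge s_2\ge\cdots$. If $t>0$ is rational and $s_{i+1}\le 1/t\le s_i$, then
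$$\hvol(y,X_i)\ge n^ne^{\mu(\omega,t)}\qquad\text{for all }y\in X_i.$$
\end{corollary}

In the program of Song and Tian \cite{ST}, the K\"ahler--Ricci flow starting from $\omega$ lives on $X_i$ at time $t$. The corollary is what Perelman's monotonicity formula would give if it were known across the surgeries, and if the volume densities of the singular flow were known to be $\hvol/n^n$. Our proof does not use the flow. Han, Qi and Zhuang \cite{HQZ} bounded local volumes along any general type MMP by an algebraic invariant of the initial pair. The bound above depends only on the Riemannian manifold $(X,\omega)$ and the time.

\begin{corollary}\label{c-index}
In the setting of Theorem \ref{t-main}(2), every $\Q$-Cartier Weil divisor on $X'$ has local Cartier index at most $e^{-\mu(\omega,t)}$. There is $\varepsilon_n>0$, depending only on $n$, such that $X'$ is smooth if $\mu(\omega,t)>-\varepsilon_n$.
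\end{corollary}

The same method gives a metric form of Odaka's theorem. Let $S$ be the scalar curvature of $\omega$, let $\omega_\FS\in 2\pi c_1(L)$ be a Fubini--Study form, and put
$$Q_\kappa(f)=\int(\kappa|\partial f|^2+Sf^2)\,dV .$$

\begin{theorem}\label{t-scal}
Let $\omega$ be a tame K\"ahler metric on a normal polarized variety $(X,L)$. The conclusions of Theorem \ref{t-main}(1) also hold under either of the following assumptions.
\begin{enumerate}
\item[(a)] For some $0<\kappa\le\frac{4n}{n-1}$ and $C,C'>0$, all test functions satisfy
$$\|f\|^2_{L^{2n/(n-1)}}\le C\,Q_\kappa(f)+C'\|f\|^2_{L^2}.$$
\item[(b)] $S$ is bounded below, and $\omega^n/\omega_\FS^n\in L^r(\omega_\FS^n)$ for some $r>1$.
\end{enumerate}
Conversely, if $X$ is klt, then $2\pi c_1(L)$ contains a tame metric satisfying {\rm(b)}.
\end{theorem}

The conformal Laplacian corresponds to $\kappa=\frac{4n-2}{n-1}$, so (a) covers metrics with positive Yamabe constant. The range of $\kappa$ is optimal (Example \ref{e-cone}). By (b), a $\Q$-Gorenstein variety with a tame constant scalar curvature metric of $L^r$ density must be klt.

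The proof tests the entropy on a pluricanonical form which peaks at $y$. The positivity theorem of Berndtsson and P\u aun forces this form to concentrate on a set whose volume is governed by $\hvol(y,X')$. The closest earlier results bound Perelman's entropy by invariants of degenerations: see Dervan--Sz\'ekelyhidi \cite{DeS} and Han--Li \cite{HL} for Fano varieties, Inoue \cite{Ino} for polarized manifolds, and the related work of Sun--Zhang \cite{SZ} on shrinking solitons. Our use of convexity follows Berndtsson--Lempert \cite{BL}, the envelopes are those of Ross--Witt Nystr\"om \cite{RW}, and the count of sections goes back to Fujita \cite{Fuj} and Liu \cite{Liu}.

We leave open whether tameness can be dropped, and whether the inequality is asymptotically attained on every klt variety. The method needs the scaling divisor $L$, so it says nothing about the termination of arbitrary sequences of flips.

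\section{Log canonical models}

We write $dd^c=i\partial\bar\partial$ and denote metrics on $\Q$-line bundles by their local weights. For a K\"ahler form $\omega$ we put
$$\Delta=\operatorname{tr}_\omega dd^c,\qquad \Ric\omega=-dd^c\log\omega^n,\qquad S=\operatorname{tr}_\omega\Ric\omega,\qquad dV=\omega^n/n!.$$
From now on $X$ is a normal projective variety and $L$ is an ample $\Q$-divisor.

\begin{definition}\label{d-tame}
A \emph{tame K\"ahler metric} is a current $\omega=dd^c\phi$, where $\phi$ is a bounded plurisubharmonic (psh) metric on $L$, with the following property. There is a Zariski closed subset $Z\supset\operatorname{Sing}X$ of codimension at least $2$ such that $\omega$ is a smooth K\"ahler form on $U=X\setminus Z$, and near $Z$
$$\omega^n\ge c\cdot\operatorname{dist}_\FS(\,\cdot\,,Z)^N\,\omega_\FS^n\qquad\text{for some }c,N>0.$$
A \emph{test function} is a bounded $W^{1,2}$ function with compact support in $U$. For $t>0$, the \emph{entropy} is
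$$\mu(\omega,t)=\inf\Big\{t\,Q_4(f)-\int f^2\log f^2\,dV\Big\}-n\log(2\pi t)-2n,$$
where $f$ runs over the test functions with $\int f^2dV=1$.
\end{definition}

Smooth test functions give the same infimum. Thus $\mu(\omega,t)$ is Perelman's entropy of the Riemannian manifold $U$ at scale $t/2$.

\begin{definition}\label{d-model}
Let $t>0$ be rational and $k=1/t$. A \emph{model of $(X,L)$ at time $t$} is a normal projective variety $X'$ with a birational map $X\dashrightarrow X'$ whose inverse contracts no divisor, such that
\begin{enumerate}
\item $K_{X'}$ and the birational transform $L'$ of $L$ are $\Q$-Cartier,
\item $K_{X'}+kL'$ is semiample,
\item $H^0(X,m(K_X+kL))=H^0(X',m(K_{X'}+kL'))$ for sufficiently divisible $m$.
\end{enumerate}
\end{definition}

We fix a tame metric $\omega$. Our first task is to show that integration by parts on $U$ produces no boundary term. Let $p\colon W\to X$ be a resolution which is an isomorphism over $U$, such that $D=p^{-1}(Z)$ is a divisor. Put $\psi=\log|s_D|^2\le0$, using a smooth metric on $\mathcal O_W(D)$. If $Z=\emptyset$, we take $\psi=0$.

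\begin{lemma}\label{l-cut}
There are functions $\chi_j\in C_c^\infty(U)$ with $0\le\chi_j\le1$ and $\chi_j\to1$ pointwise, such that
$$\int_U\big(|\partial\chi_j|^2+(1+|\psi|)\,|\Delta\chi_j^2|\big)\,dV\longrightarrow0.$$
\end{lemma}

\begin{proof}
On $U$ we have $dd^c\psi=-\Theta$, where $\Theta\in2\pi c_1(D)$ is smooth on $W$. As $\phi$ is bounded, the Bedford--Taylor product $\Theta\wedge(p^*\omega)^{n-1}$ is a finite signed measure with no mass on $D$. Its integral is $(2\pi)^nD\cdot(p^*L)^{n-1}$, which vanishes because $Z$ has codimension at least $2$. Hence $\Delta\psi$ is integrable on $U$ with integral zero. Integrating by parts, we get
$$e(i):=\int_{\{i<-\psi<i+1\}}|\partial\psi|^2\,dV=-\int_U\min\{1,(\psi+i+1)_+\}\,\Delta\psi\,dV\longrightarrow0$$
as $i\to\infty$.

Choose a smooth function $0\le\gamma\le1$ which is $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$, and set $\chi_j=\gamma(-\psi/j)$. Its derivatives are supported in $\{j\le-\psi\le2j\}$, where
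$$|\partial\chi_j|^2+|\Delta\chi_j^2|\le C\big(j^{-2}|\partial\psi|^2+j^{-1}|\Delta\psi|\big).$$
So the integral in the statement is at most a constant times
$$\frac1j\sum_{i=j}^{2j-1}e(i)+\int_{\{-\psi\ge j\}}|\Delta\psi|\,dV,$$
which tends to zero.
\end{proof}

Let $k>0$ be rational, let $mkL$ be Cartier, and let $0\ne\sigma\in H^0(X,m(K_X+kL))$. We call $\sigma$ an \emph{adjoint form of weight $k$}. It defines a measure on $U$, which we write as
$$|\sigma|^{2/m}e^{-k\phi}=e^w\,dV.$$
Locally $w=\frac1m\log|g|^2-k\phi-\log\det(\phi_{i\bar j})+\mathrm{const}$, with $g$ holomorphic. Moreover $\sigma$ has poles of finite order along $D$, and $\omega$ is tame. Therefore
\begin{equation}\label{e-w}
\Delta w=S-nk\ \text{ on }\{\sigma\ne0\},\qquad w\le C(1+|\psi|)\ \text{ on }U.
\end{equation}

\begin{lemma}\label{l-test}
Let $\kappa,l>0$ and $f=\min\{e^{2w/\kappa},l\}$. Then $\chi_jf$ is a test function, and
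$$\lim_{j\to\infty}Q_\kappa(\chi_jf)=nk\int_Uf^2\,dV.$$
\end{lemma}

\begin{proof}
Put $h(s)=\min\{e^{2s/\kappa},l\}$ and $H(s)=\int_{-\infty}^sh^2$. Then $H$ is $C^{1,1}$, and $H''=2hh'=\kappa(h')^2$ almost everywhere. By \eqref{e-w}, away from the zeros of $\sigma$,
\begin{equation}\label{e-H}
\Delta H(w)=(S-nk)f^2+\kappa|\partial f|^2.
\end{equation}
Near a zero of $\sigma$, each of $f$ and $H(w)$ is a smooth function times a positive power of $|g|$. Such a power is a bounded psh function. So it lies in $W^{1,2}_{loc}$, and its Laplacian has no mass on $\{g=0\}$. Thus $\chi_jf$ is a test function, and \eqref{e-H} holds on $U$ in the sense of distributions.

We have
$$|\partial(\chi_jf)|^2=\chi_j^2|\partial f|^2+f^2|\partial\chi_j|^2+\tfrac12\operatorname{Re}\langle\partial\chi_j^2,\partial f^2\rangle.$$
Using \eqref{e-H} and integrating by parts, we find
$$Q_\kappa(\chi_jf)=nk\int\chi_j^2f^2dV+\int H(w)\,\Delta\chi_j^2\,dV+\kappa\int f^2\big(|\partial\chi_j|^2-\tfrac12\Delta\chi_j^2\big)dV.$$
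The function $f$ is bounded, and $0\le H(w)\le C(1+|\psi|)$ by \eqref{e-w}. So the last two integrals tend to zero by Lemma \ref{l-cut}.
\end{proof}

For a probability measure $P=\rho\,dV$, we write $\Ent(P)=\int\rho\log\rho\,dV$.

\begin{proposition}\label{p-ent}
Assume $\mu(\omega,t)>-\infty$. Then every adjoint form $\sigma$, of any weight $k$, has finite mass $\int_Ue^wdV$. The probability measure $P_\sigma$ proportional to $e^wdV$ satisfies
$$\Ent(P_\sigma)\le ntk-n\log(2\pi t)-2n-\mu(\omega,t).$$
\end{proposition}

\begin{proof}
Let $f_l=\min\{e^{w/2},l\}$ and $\rho_l=f_l^2/\int f_l^2dV$. Insert $\chi_jf_l/\|\chi_jf_l\|_{L^2}$ in the definition of $\mu(\omega,t)$ and let $j\to\infty$. By Lemma \ref{l-test} with $\kappa=4$ and dominated convergence, $\rho_l\,dV$ satisfies the stated inequality for every $l$.

Since $U$ has finite volume, it follows that the $\rho_l$ are uniformly integrable. If $\int e^wdV$ were infinite, they would converge to zero pointwise, hence in $L^1$. This contradicts $\int\rho_l\,dV=1$. So the mass is finite and $\rho_l$ converges pointwise to the density of $P_\sigma$. We conclude by Fatou's lemma, as $\rho\log\rho\ge-1/e$.
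\end{proof}

Next we relate adjoint forms to discrepancies. Let $X'$ be a model at time $1/k$, and let $E$ be a prime divisor over $X'$. From now on $W$ denotes a common log resolution containing $E$, with morphisms $p\colon W\to X$ and $q\colon W\to X'$. By the negativity lemma, $q^*L'=p^*L+B$, where $B\ge0$ is $q$-exceptional. Hence
\begin{equation}\label{e-F}
K_W+kp^*L=q^*(K_{X'}+kL')+F,\qquad F=K_{W/X'}-kB.
\end{equation}
We set
\begin{equation}\label{e-ab}
A=A_{X'}(E),\qquad b=\operatorname{mult}_EB\ge0,\qquad a=A-kb,
\end{equation}
so that the coefficient of $E$ in $F$ is $a-1$.

\begin{lemma}\label{l-klt}
Assume that every adjoint form has finite mass. Then $a>0$ in \eqref{e-ab}, every model at a time $t$ is klt, and the conclusions of Theorem \ref{t-main}(1) hold.
\end{lemma}

\begin{proof}
Choose a section of $m(K_{X'}+kL')$ which does not vanish identically on $q(E)$. It is an adjoint form by Definition \ref{d-model}(3). Near a general point of $E=\{z_1=0\}$, its measure has density comparable to $|z_1|^{2(a-1)}$. So $a>0$, and $A\ge a>0$.

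For $m$ fixed and $k$ a sufficiently divisible integer, the sheaf $\mathcal O_X(m(K_X+kL))$ is globally generated. Thus for every local section $\eta$ of $\mathcal O_X(mK_X)$, the measure $|\eta|^{2/m}$ has locally finite mass. In particular $\eta$ has a pole of order less than $m$ along each divisor over its domain.

A normal variety is \emph{pseudo-lc} if all such poles have order at most $m$. By Hashizume's theorem \cite{Has}, a pseudo-lc variety has a log canonical model, and this model is small. For $k\gg0$, the sum of $K_{X^{lc}}$ and the pull-back of $kL$ is ample. So $X^{lc}$ is a model at time $1/k$, and it is klt by the first paragraph. If $K_X$ is $\Q$-Cartier, then $K_{X^{lc}}$ is both ample and trivial over $X$, so $X^{lc}=X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}(1)]
Combine Proposition \ref{p-ent} and Lemma \ref{l-klt}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-scal}]
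By Lemma \ref{l-klt}, it is enough to prove that $\int e^wdV<\infty$ for every adjoint form.

Assume (a). Put $\nu=\frac{2n}{n-1}$ and $f_l=\min\{e^{2w/\kappa},l\}$. Lemma \ref{l-test} gives $\|f_l\|_{L^\nu}^2\le C\|f_l\|_{L^2}^2$ with $C$ independent of $l$. By H\"older's inequality, for any $M>0$,
$$\|f_l\|_{L^2}^2\le M^2V(U)+V(\{e^{2w/\kappa}>M\})^{1/n}\,\|f_l\|_{L^\nu}^2.$$
Taking $M$ large, we see that $\|f_l\|_{L^\nu}$ is bounded independently of $l$. Hence $e^{2\nu w/\kappa}$ is integrable, and so is $e^w$ because $2\nu/\kappa\ge1$.

Now assume (b). We use an auxiliary Monge--Amp\`ere equation, an idea due to Guo, Phong, Song and Sturm \cite{GPSS}.

\begin{lemma}\label{l-fk}
Let $G\subset U$ be open, with $\delta=V(G)/V(U)$ positive and sufficiently small. Every test function $f$ which vanishes outside $G$ satisfies
$$\int f^2dV\le C\delta^{1/(2n)}\int|\partial f|^2dV,$$
where $C$ is independent of $G$ and $f$.
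\end{lemma}

\begin{proof}
Let $\varrho=\omega^n/\omega_\FS^n$. Interpolating between $L^1$ and $L^r$, we find $r'>1$, independent of $G$, such that $\|\delta^{-1}1_G\,\varrho\|_{L^{r'}}\le C\delta^{-1/2}$.

On a resolution, a measure of the correct total mass with $L^{r'}$ density $\varrho'$ is the Monge--Amp\`ere measure of a psh metric on $L$ whose difference from a fixed smooth metric has oscillation at most $C\|\varrho'\|_{L^{r'}}^{1/n}$ \cite[Theorem 4.1]{BEGZ}. So there is a bounded function $v$ with $\omega+dd^cv\ge0$,
$$(\omega+dd^cv)^n=\delta^{-1}1_G\,\omega^n,\qquad 0\le v\le R:=C\delta^{-1/(2n)}.$$
The arithmetic--geometric mean inequality, valid for bounded potentials by \cite{Din}, gives $\Delta v\ge n\delta^{-1/n}1_G-n$ on $U$ in the sense of distributions.

The function $u=2R-v$ lies in $W^{1,2}_{loc}(U)$, and $R\le u\le2R$. Testing the last inequality against $f^2/u$ yields
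$$n(\delta^{-1/n}-1)\int\frac{f^2}{u}\,dV\le\operatorname{Re}\int\Big\langle\partial u,\partial\frac{f^2}{u}\Big\rangle dV\le\int|\partial f|^2dV,$$
and the lemma follows.
\end{proof}

Let $f_l=\min\{e^{w/2},l\}$. Since $S$ is bounded below, Lemma \ref{l-test} gives
$$\limsup_{j\to\infty}\int|\partial(\chi_jf_l)|^2dV\le C\int f_l^2\,dV.$$
We may assume that $w$ is unbounded above. Apply Lemma \ref{l-fk} to $(\chi_jf_l-M)_+$ and $G=\{e^{w/2}>M\}$. For $M$ large and independent of $l$, we obtain $\|(f_l-M)_+\|_{L^2}\le\frac12\|f_l\|_{L^2}$. Therefore $\|f_l\|_{L^2}\le2M\,V(U)^{1/2}$, and $e^w$ is integrable.

For the converse, let $X$ be klt, and let $\Omega$ be the volume form on its regular locus given by a smooth metric on $K_X$. Then $\Omega\ge c\,\omega_\FS^n$, the density of $\Omega$ lies in $L^r$ for some $r>1$, and $\Ric\Omega\ge-C\omega_\FS$ for some $C>0$. By \cite{EGZ}, the equation
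$$(\omega_\FS+dd^cu)^n=e^{Cu}\,\Omega$$
has a bounded solution which is smooth on the regular locus. The metric $\omega=\omega_\FS+dd^cu$ is tame and has $\Ric\omega\ge-C\omega$, so it satisfies (b).
\end{proof}

\section{Local volumes}

Proposition \ref{p-ent} bounds $\Ent(P_\sigma)$ from above for all adjoint forms. In this section we find one form for which $\Ent(P_\sigma)$ is bounded from below in terms of the local volume. Recall that for a divisor $E$ centered at $y\in X'$,
$$\vol(E)=\lim_{s\to\infty}\frac{n!}{s^n}\dim\mathcal O_{X',y}/\mathfrak a_s,\qquad\mathfrak a_s=\{g:\operatorname{ord}_Eg\ge s\}.$$
We use two known results on a projective manifold $W$.

\begin{itemize}
\item[(E)] \emph{Envelopes} \cite[Theorem 3.8]{DDL}. Let $\phi$ and $\eta$ be psh metrics on a big $\Q$-line bundle, with $\phi$ bounded. Let $\phi'$ be the regularized supremum of the psh metrics which are at most $\phi$ and at most $\eta+O(1)$. Then, for the non-pluripolar products,
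$$(dd^c\phi')^n\le1_{\{\phi'=\phi\}}(dd^c\phi)^n.$$
\item[(B)] \emph{Bergman kernels} \cite{BP,PT}. Let $N$ be a line bundle on $W$, and let $(\Phi_\zeta)_{\zeta\in\C}$ be a psh metric on its pull-back to $W\times\C$. Assume that $I_\zeta(\sigma)=\int_W|\sigma|^{2/m}e^{-\Phi_\zeta/m}$ is finite and continuous in $\zeta$ and $\sigma\in H^0(W,mK_W+N)$. Then for $z$ outside the base locus, the function
$$\zeta\longmapsto\log\sup_{\sigma\ne0}\ |\sigma(z)|^{2/m}/I_\zeta(\sigma)$$
is subharmonic.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{t-main}(2)]
By Proposition \ref{p-ent} and Lemma \ref{l-klt}, all adjoint forms have finite mass and $X'$ is klt. We may assume $\mu(\omega,t)>-\infty$. Put $k=1/t$, fix a divisor $E$ with center $y$, and keep the notation of \eqref{e-F} and \eqref{e-ab}. We have to show that
\begin{equation}\label{e-goal}
\mu(\omega,t)\le\log\big(A^n\vol(E)/n^n\big).
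\end{equation}
We regard $\phi$ as a metric on $p^*L$, and $dV$ as a measure on $W$ with no mass on proper subvarieties.

Let $\Lambda$ be the supremum of the $\lambda$ such that $p^*L-\lambda E$ is big. For rational $\lambda\in[0,\Lambda)$, let $\phi_\lambda$ be the largest psh metric on $p^*L$ with
$$\phi_\lambda\le\phi,\qquad dd^c\phi_\lambda\ge2\pi\lambda[E].$$
These metrics decrease with $\lambda$, and $\phi_0=\phi$. Define a bounded Borel function on $W$ by
$$\tau(z)=\sup\{\lambda:\phi_\lambda(z)=\phi(z)\}.$$

\begin{lemma}\label{l-vol}
For all $\lambda\ge0$ we have $V(\{\tau<\lambda\})\le(2\pi)^n\vol(E)(\lambda+b)^n/n!$.
\end{lemma}

\begin{proof}
It suffices to treat rational $\lambda$. For divisible $m$, multiplication by the canonical section of $mB$ embeds $H^0(W,mp^*L)$ in $H^0(X',mL')$, and raises orders along $E$ by $mb$. So the sections of order at least $m\lambda$ along $E$ form the kernel of a linear map to $\mathcal O_{X',y}/\mathfrak a_{m(\lambda+b)}$. Hence
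\begin{equation}\label{e-count}
L^n-\vol(p^*L-\lambda E)\le\vol(E)(\lambda+b)^n.
\end{equation}
As $V(W)=(2\pi)^nL^n/n!$, this proves the lemma for $\lambda\ge\Lambda$.

Let $\lambda<\Lambda$. Let $\eta$ be the sum of the metric on $\lambda E$ with curvature $2\pi\lambda[E]$ and a psh metric with minimal singularities on $p^*L-\lambda E$. Then $\phi_\lambda$ is the envelope in (E), and $\phi_\lambda-\eta$ is bounded. So the total mass of $(dd^c\phi_\lambda)^n$ is $(2\pi)^n\vol(p^*L-\lambda E)$ \cite{BEGZ}. By (E),
$$V(\{\phi_\lambda=\phi\})\ge(2\pi)^n\vol(p^*L-\lambda E)/n!.$$
This set is disjoint from $\{\tau<\lambda\}$, so we conclude by \eqref{e-count}.
\end{proof}

Fix a sufficiently divisible $m$ such that $m(K_{X'}+kL')$ is base point free, and trivialize this line bundle near $y$. Let $\mathcal H$ be its space of sections, which consists of adjoint forms of weight $k$. Choose $\sigma_y\in\mathcal H\setminus\{0\}$ which maximizes
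$$|\sigma(y)|^{2/m}\Big/\int_W|\sigma|^{2/m}e^{-k\phi},$$
and put $P=P_{\sigma_y}$. The maximum exists because $\mathcal H$ has finite dimension.

\begin{lemma}\label{l-mean}
We have $k\int\tau\,dP\le a$.
\end{lemma}

\begin{proof}
Let $J\subset[0,\Lambda)$ be a finite set of rational numbers containing $0$. For $s\in\mathbb R$ put
$$\phi^s=\max_{\lambda\in J}(\phi_\lambda+\lambda s),\qquad
\mathcal K(s)=\log\sup_{\sigma\in\mathcal H\setminus\{0\}}\frac{|\sigma(y)|^{2/m}}{\int_W|\sigma|^{2/m}e^{-k\phi^s}}.$$
Then $\phi^0=\phi$. The metrics $\phi^s$ are bounded and uniformly Lipschitz in $s$, and $\phi^{\operatorname{Re}\zeta}$ is psh on $W\times\C$.

We first check that $\mathcal K$ is convex. Write $F=F^+-F^-$ with $F^\pm$ effective and without common components, and put $N=m(F^-+kp^*L)$. As $F^+$ is $q$-exceptional, \eqref{e-F} gives $\mathcal H=H^0(W,mK_W+N)$. Equip $N$ with the sum of $mk\phi^{\operatorname{Re}\zeta}$ and the singular metric defined by $mF^-$. Then $I_\zeta(\sigma)$ is the denominator above, with $s=\operatorname{Re}\zeta$, and it is finite and continuous. By (B), the function obtained from $\mathcal K$ by replacing $y$ with a general nearby point $z\in X'$ is convex. It depends continuously on $z$, so $\mathcal K$ is convex too.

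Next we bound the growth of $\mathcal K$. Take a small coordinate polydisc centered at a general point of $E=\{z_1=0\}$. There $\phi_\lambda\le\lambda\log|z_1|^2+C$ for $\lambda\in J$, so
$$\phi^s\le C\qquad\text{on }\{|z_1|^2\le e^{-s}\}.$$
By \eqref{e-F}, the density of $|\sigma|^{2/m}$ is uniformly comparable to $|g|^{2/m}|z_1|^{2(a-1)}$, where $g$ is holomorphic and $g(0)=\sigma(y)$. The mean value inequality for the psh function $|g|^{2/m}$ gives, for $s\gg0$,
$$\int_W|\sigma|^{2/m}e^{-k\phi^s}\ge c\,|\sigma(y)|^{2/m}e^{-as},$$
with $c>0$ independent of $\sigma$ and $s$. Thus $\mathcal K(s)\le as+C$ for large $s$. By convexity,
$$\mathcal K(s)\le\mathcal K(0)+as\qquad\text{for all }s\ge0.$$

Finally, let $\tau_J(z)=\max\{\lambda\in J:\phi_\lambda(z)=\phi(z)\}$. Then $\phi^s\ge\phi+s\tau_J$. Using $\sigma_y$ as a competitor in the definition of $\mathcal K(s)$, we get for $s\ge0$
$$\int e^{-ks\tau_J}dP\ \ge\ \int e^{-k(\phi^s-\phi)}dP\ \ge\ e^{\mathcal K(0)-\mathcal K(s)}\ \ge\ e^{-as}.$$
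Both ends equal $1$ at $s=0$. Comparing their derivatives there gives $k\int\tau_J\,dP\le a$. As $J$ exhausts the rational numbers in $[0,\Lambda)$, the functions $\tau_J$ increase to $\tau$.
\end{proof}

Put $T=k(\tau+b)$. By Lemma \ref{l-mean}, \eqref{e-ab} and Lemma \ref{l-vol},
$$\int T\,dP\le A,\qquad V(\{T<x\})\le(2\pi t)^n\vol(E)\,\frac{x^n}{n!}\quad(x\ge0).$$
So for every $\beta>0$,
$$\int e^{-\beta T}dV=\int_0^\infty\beta e^{-\beta x}\,V(\{T<x\})\,dx\le(2\pi t)^n\vol(E)\,\beta^{-n}.$$
Jensen's inequality gives $\Ent(P)\ge-\beta\int T\,dP-\log\int e^{-\beta T}dV$. With $\beta=n/A$, we obtain
$$\Ent(P)\ge-n-n\log(2\pi t)-\log\big(A^n\vol(E)/n^n\big).$$
On the other hand, since $tk=1$, Proposition \ref{p-ent} says that
$$\Ent(P)\le-n-n\log(2\pi t)-\mu(\omega,t).$$
These two inequalities give \eqref{e-goal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-mmp}]
The metric $\omega$ is tame with $Z=\emptyset$, and its entropy is finite by the logarithmic Sobolev inequality. Put $k=1/t$. The variety $X_i$ is $\Q$-factorial, the map $X\dashrightarrow X_i$ is $(K_X+kL)$-non-positive, and the transform of $K_X+kL$ is nef. As $kL$ is $\Q$-linearly equivalent to a big klt boundary, this transform is semiample \cite{BCHM}. So $X_i$ is a model at time $t$, and Theorem \ref{t-main}(2) applies.
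\end{proof}

\begin{proof}[Proof of Corollary \ref{c-index}]
The Cartier index at $y$ of a $\Q$-Cartier Weil divisor is at most $n^n/\hvol(y,X')$ \cite[Corollary 1.4]{XZ21}. Local volumes are at most $n^n$, with equality only at smooth points \cite{LiuX}, and in a fixed dimension they accumulate only at $0$ \cite{XZ24}. Both claims now follow from Theorem \ref{t-main}(2).
\end{proof}

We end with two examples, which show that the constants in Theorems \ref{t-main} and \ref{t-scal} cannot be improved.

\begin{example}[Orbifolds]\label{e-orb}
Let $X$ have quotient singularities, and let $\omega$ be a smooth K\"ahler metric for the orbifold structure without reflections. A point with local group $G$ has local volume $n^n/|G|$ \cite{LX20}. Let $d$ be the largest order of a local group. Theorem \ref{t-main} gives $\mu(\omega,t)\le-\log d$ for small rational $t$. We claim that
$$\liminf_{t\to0}\mu(\omega,t)\ge-\log d.$$

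Cover $X$ by finitely many charts in which $\omega$ is Euclidean up to a factor $1+\epsilon$, and choose a subordinate partition $\sum\theta_i^2=1$. For a normalized test function $f$, put $m_i=\int\theta_i^2f^2dV$ and $f_i=\theta_if/\sqrt{m_i}$, omitting the indices with $m_i=0$. Then $Q_4(f)\ge\sum m_iQ_4(f_i)-C_\epsilon$, and by convexity $\Ent(f^2dV)\le\sum m_i\Ent(f_i^2dV)$. Applying the Euclidean logarithmic Sobolev inequality to the lift of each $f_i$, we get
$$\mu(\omega,t)\ge-\log d-O(\epsilon)-C_\epsilon t.$$
This proves the claim.
\end{example}

\begin{example}[Cones which are not log canonical]\label{e-cone}
Let $Y$ be a manifold of dimension $n-1$ with ample canonical class, and let $X$ be the projective cone over $(Y,K_Y)$. Then $K_X$ is $\Q$-Cartier and the vertex is not log canonical.

Choose a squared norm $\xi$ on the cone such that $dd^c\log\xi$ is the pull-back of a K\"ahler metric on $Y$, with scalar curvature $S_Y$. For $\beta>0$, take a metric on $X$ which is smooth away from the vertex and has potential $\phi=c\,\xi^\beta$ near it. This metric is tame. Near the vertex it is a Riemannian cone, with
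$$\Delta\phi=n,\qquad|\partial\phi|^2=\phi,\qquad S=\frac{S_Y/\beta-n(n-1)}{\phi}.$$
The positive function $u=\phi^{-(n-1)/2}$ satisfies $-\Delta u=\frac{(n-1)^2}{4\phi}u$. This gives Hardy's inequality
$$\int|\partial f|^2dV\ge\frac{(n-1)^2}{4}\int\frac{f^2}{\phi}\,dV$$
for test functions supported near the vertex.

If $\kappa>\frac{4n}{n-1}$ and $\beta$ is large, it follows that $Q_\kappa(f)\ge c'\int|\partial f|^2dV-C\int f^2dV$ for all test functions, with $c'>0$. A compact space with a conical singularity satisfies the usual Sobolev inequality. So the inequality in Theorem \ref{t-scal}(a) holds for this $\kappa$, although $X$ is not log canonical.
\end{example}

\end{document}
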